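\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bp}{\mathbf p}
\newcommand{\bc}{\mathbf c}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}

\title{A fourth derivative test for short exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a real function whose fourth derivative has the order of a small positive number $\lambda$. We prove that
$\sum_{m\le M}e^{2\pi i f(m)}\ll M^{\ep}(M\lambda^{1/12}+M^{5/6}+\lambda^{-1/4})$.
The exponent $1/12$, known until now for $M\gg\lambda^{-1}$, therefore holds for $M\gg\lambda^{-1/2}$. This improves both the exponent and the range in the theorem of Robert and Sargos, and proves their first conjecture. We also show that van der Corput's exponent $1/14$ holds for $M\gg\lambda^{-9/28-\ep}$, where $9/28$ is best possible. The main tool is a mean value theorem for trigonometric polynomials at the points $(f'(m),f''(m)/2)$, which we derive from decoupling for the cone.
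\end{abstract}

\noindent\emph{2020 Mathematics Subject Classification:} 11L07.\\
\emph{Key words:} exponential sums, derivative tests, decoupling.

\section{Introduction and statement of the results}

We write $e(u)=e^{2\pi iu}$ and study the sum
\[
S_M=\sum_{m=1}^M e(f(m)),
\]
where the only information on the real function $f\in C^4[1,M]$ is that
\begin{equation}\label{hyp}
\lambda\le f^{(4)}(s)\le A\lambda\qquad(1\le s\le M).
\end{equation}
Here $0<\lambda\le1$, and $A\ge1$ is fixed. Statements containing $\ep$ hold for every $\ep>0$, and implied constants depend at most on $A$ and $\ep$.

Van der Corput's bound is $S_M\ll M\lambda^{1/14}$ for $M\gg\lambda^{-4/7}$ \cite[Theorem 2.8]{GK}. Sargos \cite{S} extended it to $M\gg\lambda^{-3/7}$, and obtained the exponent $3/40$ for $M\gg\lambda^{-3/5}$. Robert and Sargos \cite[Theorem 1]{RS} then proved that
\begin{equation}\label{RS}
S_M\ll M^{1+\ep}\lambda^{1/13}\qquad\text{for }M\gg\lambda^{-8/13}.
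\end{equation}
Using Wooley's solution \cite{Woo} of the cubic case of Vinogradov's mean value problem, Robert \cite{R} and Heath-Brown \cite{HB} reached the exponent $1/12$, but only for $M\gg\lambda^{-1}$. For shorter sums, Heath-Brown \cite[Theorem 11.1]{DGW} deduced from small cap decoupling that
\[
S_M\ll M^{1-\varpi/(4\varpi+8)+\ep}+M^{8/9+\ep}\qquad(\lambda=M^{-\varpi},\ 1\le\varpi\le2).
\]
This is better than \eqref{RS} when $M>\lambda^{-4/5}$, and it attains $1/12$ only at $M=\lambda^{-1}$. Our main result is the following.

\begin{theorem}\label{T1}
Under the hypothesis \eqref{hyp}, we have
\begin{equation}\label{main}
S_M\ll M^{\ep}\bigl(M\lambda^{1/12}+M^{5/6}+\lambda^{-1/4}\bigr).
\end{equation}
In particular,
\begin{equation}\label{main2}
S_M\ll M^{1+\ep}\lambda^{1/12}\qquad\text{for }M\gg\lambda^{-1/2}.
\end{equation}
\end{theorem}

For $M<\lambda^{-3/7}$ we have a sharper estimate.

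\begin{theorem}\label{T2}
Under the hypothesis \eqref{hyp}, we have $S_M\ll M\lambda^{1/14}+\lambda^{-1/4-\ep}$.
\end{theorem}

Before turning to the proofs, we compare these results with the questions raised in \cite{RS}.

\paragraph{Exponent pairs.}
Suppose that the phase is of the kind occurring in the definition of exponent pairs \cite[\S3.3]{GK}, with $|f^{(j)}|\asymp XM^{-j}$ on $[M,2M]$. If $X\ge M^2$, then \eqref{main2} gives the bound $X^{1/12}M^{2/3+\ep}$. If $M\le X\le M^2$, the same bound follows from the pair $(1/6,2/3)$. Hence $(1/12,3/4+\ep)$ is an exponent pair. This pair is mentioned in \cite{RS} as going well beyond the conjectures made there, and it lies outside the convex hull computed by Trudgian and Yang \cite{TY}. Theorem \ref{T1} itself needs no assumption on $f'$, $f''$ or $f'''$.

\paragraph{Van der Corput's exponent.}
Conjecture 1 of \cite{RS} predicts the exponent $3/38$ for $M\gg\lambda^{-13/19}$. Theorem \ref{T1} gives it for $M\gg\lambda^{-9/19}$, and gives \eqref{RS} for $M\gg\lambda^{-6/13}$. Conjecture 2 of \cite{RS} is the statement since proved in \cite{R,HB}. Robert and Sargos suggested that its condition $M\gg\lambda^{-1}$ might be necessary, and \eqref{main2} shows that it is not.

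We do not increase the exponent $1/12$ for $M\gg\lambda^{-1}$. Nor have we been able to delete the term $M^{5/6}$ from \eqref{main}. Doing so would extend \eqref{main2} to $M\gg\lambda^{-1/3}$, the longest conceivable range.

\paragraph{Very short exponential sums.}
As noted in \cite{RS}, the function $f(s)=s^4/(100M^4)$ has $|S_M|\gg\lambda^{-1/4}$, so the last term of \eqref{main} is needed. Robert and Sargos asked for the infimum of the numbers $\beta$ such that $S_M\ll M\lambda^{1/14}$ whenever $M\gg\lambda^{-\beta}$, and they placed it between $9/28$ and $3/7$. By Theorem \ref{T2}, it is equal to $9/28$.

\paragraph{Outline of proof.}
The critical length is $M=\lambda^{-1/2}$. Put $x_m=f'(m)$, $y_m=f''(m)/2$, $z_m=f'''(m)/2$ and $H=M^{1/3}$. As in Vinogradov's method, we shift $m$ by $h\le H$. This bounds $S_M$ by $H^{-1}\sum_m|P(x_m,y_m)|$, where $P$ is a quadratic Weyl sum whose coefficients do not depend on $m$. One would next like to count coincidences among the points $(x_m,y_m)$ modulo $1$, but we cannot do this directly. Instead we replace $|P|$ by a trigonometric majorant $G$ and shift a second time:
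\[
\sum_m|P(x_m,y_m)|\ \longrightarrow\ \sum_m G(x_m,y_m)\ \longrightarrow\ \frac1N\sum_m\Bigl|\sum_{n\le N}G(x_m+2ny_m+n^2z_m,\ y_m+nz_m)\Bigr|.
\]
After a dyadic decomposition of $G$, the frequencies of the inner sum lie near a cone, and the decoupling theorem of Bourgain and Demeter \cite{BD} applies. The coincidences now have to be counted at a much finer scale, where an elementary argument suffices.

That count refines those in \cite[\S4]{RS} and \cite[\S3]{HB}. The use of cone decoupling for sums of non-negative functions comes from work on Kakeya and projection problems; see Wolff \cite{Wol} and Gan, Guo, Guth, Harris, Maldague and Wang \cite{G6}. Guth and Maldague \cite{GM} apply it in a related way to square functions for the moment curve. X.~Wang \cite[Theorem 1.1]{Wa} has recently obtained estimates analogous to the first two terms of \eqref{main} from small cap decoupling, under conditions on two consecutive derivatives of orders $d$ and $d+1$ with $d\ge4$.

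Section 2 collects some lemmas, and Section 3 contains the mean value theorem. Theorem \ref{T2} is proved in Section 4 by classical means, and Theorem \ref{T1} in Section 5.

\section{Preliminary lemmas}

\subsection{Notation and classical estimates}

Both theorems are trivial unless $\lambda$ is small in terms of $A$, which we assume. We extend $f$ to $\R$ by keeping $f^{(4)}$ constant on each side of $[1,M]$, so that \eqref{hyp} holds everywhere. We put
\[
\Lambda=\lambda^{-1/3},\qquad x=f',\qquad y=\tfrac12f'',\qquad z=\tfrac12f''',
\]
so that $x'=2y$, $y'=z$ and $\lambda/2\le z'\le A\lambda/2$. For a real number $u$, the distance to the nearest integer is $\|u\|$. For a bounded interval $I$ of length $|I|$, we write $S(I)=\sum_{m\in I}e(f(m))$. For integers $k\ge1$ and $\nu$, we write
\begin{equation}\label{Delta}
\Delta_I(k,\nu)=\sup_{s\in I}|kz(s)-\nu|,\qquad\text{so that}\qquad \Delta_I(k,\nu)\ge\tfrac14k\lambda|I|.
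\end{equation}

\begin{lemma}\label{Lclass}
Let $M\ge1$, let $|I|\le M$, and let $g\in C^2(I)$ be real. Put $S=\sum_{m\in I}e(g(m))$.
\begin{enumerate}
\item[(a)] For each integer $1\le H\le M$,
\[
|S|^2\ll\frac{M^2}H+\frac MH\sum_{h=1}^H\Bigl|\sum_{m,\,m+h\in I}e\bigl(g(m+h)-g(m)\bigr)\Bigr|.
\]
\item[(b)] If $g'$ is monotonic and $\|g'(s)\|\ge\delta>0$ on $I$, then $S\ll1/\delta$.
\item[(c)] If $|g''|\asymp\rho$ on $I$, then $S\ll M\rho^{1/2}+\rho^{-1/2}$.
\item[(d)] If $|g'|\asymp\rho$ on $I$, the set of $s\in I$ with $\|g(s)\|\le\delta$ is covered by $O(1+M\rho+\delta)$ intervals of length $O(\delta/\rho)$.
\end{enumerate}
\end{lemma}

The first three parts are Lemma 2.5 and Theorems 2.1 and 2.2 of \cite{GK}. For the last, consider separately each integer within $\delta$ of $g(I)$.

\subsection{Lattice points in a thin region}

\begin{lemma}\label{Llat}
Let $\mathcal L$ be the set of $(k,\nu)\in\Z^2$ with $1\le k\le\kappa$ and $\Delta_I(k,\nu)\le\delta$. Then either $\#\mathcal L\ll\kappa\delta$, or $\mathcal L$ consists of multiples of one coprime pair $(q,a)$ with $q\ge1$. In the second case,
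\[
\#\mathcal L\le\min\bigl(\kappa/q,\ \delta/\Delta_I(q,a)\bigr).
\]
\end{lemma}

\begin{proof}
The convex hull of $\mathcal L\cup\{0\}$ has area at most $2\kappa\delta$. If this area is positive, Pick's formula shows that $\#\mathcal L$ is at most four times the area. Otherwise $\mathcal L$ lies on a line through the origin, and we use $\Delta_I(lq,la)=l\Delta_I(q,a)$.
\end{proof}

\subsection{Third derivative close to a rational number}

\begin{lemma}\label{Lmaj}
Let $|I|\le M$. Let $q,a$ be coprime, with $1\le q\le\Lambda$ and $\Delta=\Delta_I(q,a)\le1$. Then
\[
S(I)\ll\lambda^{-\ep}\bigl(M\Delta^{1/6}+M\lambda^{1/12}+\lambda^{-1/4}\bigr).
\]
\end{lemma}

\begin{proof}
The part of $I$ where $|qz-a|\le\lambda$ has length at most $4$. The rest splits into $O(\log(1/\lambda))$ intervals, on each of which $|qz-a|$ varies by a factor at most $2$. So we may assume that $|qz-a|\ge\Delta/2$ on $I$, and that $M=|I|\ge1$.

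For $h\ge1$, let $S^{(h)}$ be the inner sum in Lemma \ref{Lclass}(a) with $g=f$. Write $f(s+h)-f(s)=ahs^2/q+g_h(s)$. When $s,s+h\in I$, we have
\[
|g_h''(s)|=2\Bigl|\int_s^{s+h}\Bigl(z(u)-\frac aq\Bigr)du\Bigr|\asymp\rho,\qquad\text{where }\rho=\frac{h\Delta}q .
\]
Let $d=(h,q)$ and $q'=q/d$. The function $e(ahm^2/q)$ has period $q'$, and its finite Fourier coefficients are normalized Gauss sums, of modulus at most $(2/q')^{1/2}$. Therefore
\[
S^{(h)}\ll q'^{-1/2}\sum_{j=1}^{q'}\Bigl|\sum_{m,\,m+h\in I}e\bigl(g_h(m)+jm/q'\bigr)\Bigr|.
\]
The sum over $j$ is $\ll(1+q'\rho M)\rho^{-1/2}+q'\log2q'$. If $\rho M\ge1$, this follows from Lemma \ref{Lclass}(c). If $\rho M<1$, we use part (c) for the $O(1+q'\rho M)$ values of $j$ for which $g_h'+j/q'$ comes within $1/q'$ of an integer, and part (b) for the others. Thus
\[
S^{(h)}\ll M(h\Delta)^{1/2}+(h\Delta/d)^{-1/2}+q^{1/2}\log2q .
\]
We have $\sum_{h\le H}((h,q)/h)^{1/2}\ll q^\ep H^{1/2}$, so Lemma \ref{Lclass}(a) gives
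\[
|S(I)|^2\ll q^\ep\bigl(M^2H^{-1}+M^2(H\Delta)^{1/2}+M(H\Delta)^{-1/2}+Mq^{1/2}\bigr).
\]
Let $H$ be the integer part of $\min\{M,\max(\Delta^{-1/3},(\Delta M)^{-1})\}$. Then
\[
S(I)\ll q^\ep\bigl(M\Delta^{1/6}+(M/\Delta)^{1/4}+M^{3/4}+M^{1/2}q^{1/4}\bigr).
\]
By \eqref{Delta}, the second term is $O(\lambda^{-1/4})$. The last two terms are at most $M\lambda^{1/12}+\lambda^{-1/4}$, because
\[
M^{3/4}=(M\lambda^{1/12})^{3/4}(\lambda^{-1/4})^{1/4},\qquad M^{1/2}q^{1/4}\le(M\lambda^{1/12})^{1/2}(\lambda^{-1/4})^{1/2}.\qedhere
\]
\end{proof}

\subsection{Trigonometric polynomials}

Let $\T=\R/\Z$. We say that $P(X,Y)=\sum c(r,t)e(rX+tY)$ has \emph{degree at most $(U,V)$} if all its frequencies satisfy $|r|\le U$ and $|t|\le V$. Its norm in $L^p(\T^2)$ is $\|P\|_p$.

\begin{lemma}\label{Ltrig}
Let $P$ have degree at most $(U,V)$, where $U,V\ge1$.
\begin{enumerate}
\item[(a)] We have $\|P\|_\infty\ll(UV)^{1/6}\|P\|_6$.
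\item[(b)] We have $\|\partial_X^i\partial_Y^jP\|_6\le(2\pi U)^i(2\pi V)^j\|P\|_6$.
\item[(c)] If $U,V$ are integers, there is a real trigonometric polynomial $G\ge|P|$ of degree at most $(2U,2V)$ with $\|G\|_6\le9\|P\|_6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cauchy's inequality gives $\|P^3\|_\infty\ll(UV)^{1/2}\|P^3\|_2$, which is (a). Part (b) is Bernstein's inequality in $L^6$ \cite[Chapter X]{Z}. For (c), let $\mathcal F_U(X)=\sum_{|r|<U}(1-|r|/U)e(rX)$ be Fej\'er's kernel. Convolution with $(2\mathcal F_{2U}-\mathcal F_U)\otimes(2\mathcal F_{2V}-\mathcal F_V)$ leaves $P$ unchanged. So we may take for $G$ the convolution of $|P|$ with $(2\mathcal F_{2U}+\mathcal F_U)\otimes(2\mathcal F_{2V}+\mathcal F_V)$.
\end{proof}

\subsection{Bourgain and Demeter's decoupling inequality}

\begin{lemma}\label{Ldec}
Let $C\ge1$ be fixed and let $K\ge1$. For each integer $0\le j\le K$, let $\Phi_j$ be a Schwartz function on $\R^3$ whose Fourier transform is supported in
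\[
\Gamma_j=\Bigl\{\xi:\ \frac12\le\xi_1\le3,\quad\Bigl|\frac{\xi_2}{\xi_1}-\frac jK\Bigr|\le\frac CK,\quad\Bigl|\xi_3-\frac{\xi_2^2}{\xi_1}\Bigr|\le\frac C{K^2}\Bigr\}.
\]
Then
\[
\int_{\R^3}\Bigl|\sum_j\Phi_j\Bigr|^6\ll_{C,\ep} K^{2+\ep}\sum_j\int_{\R^3}|\Phi_j|^6 .
\]
\end{lemma}

A linear change of variables turns $\xi_1\xi_3=\xi_2^2$ into the light cone, and the $\Gamma_j$ into boundedly overlapping sectors of angle $O(1/K)$ and thickness $O(K^{-2})$. Theorem 1.2 of \cite{BD}, with $n=3$ and $p=6$, then gives $\|\sum\Phi_j\|_6\ll K^\ep(\sum\|\Phi_j\|_6^2)^{1/2}$, and the lemma follows by H\"older's inequality. This is the only deep result that we use.

\section{The mean value problem}

\subsection{Statement of the result}

We call a coprime pair $(q,a)$ \emph{exceptional} for $I$ if
\[
1\le q\le\Lambda/2\qquad\text{and}\qquad\Delta_I(q,a)<1/\Lambda .
\]
There is at most one such pair, since two of them would give
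\[
1\le|qa'-q'a|\le q'\Delta_I(q,a)+q\Delta_I(q',a')<1 .
\]
An exceptional pair for $I$ is also exceptional for every subinterval. We call $I$ \emph{regular} if it has no exceptional pair, or if its exceptional pair satisfies
\begin{equation}\label{reg}
|qz(s)-a|\ge\Delta/2\quad(s\in I)\qquad\text{and}\qquad\Delta|I|\ge1,\qquad\text{where }\Delta=\Delta_I(q,a).
\end{equation}

\begin{theorem}\label{T3}
Let $I$ be a regular interval of length $M\ge\lambda^{-2/5}$. Let $U,V$ be positive integers with $U\le V\le\Lambda/2$ and $4UV\le M$. Then every trigonometric polynomial $P$ of degree at most $(U,V)$ satisfies
\[
\sum_{m\in I}|P(x_m,y_m)|\ll M^{1+\ep}\|P\|_6 .
\]
\end{theorem}

The interval $I$ is fixed for the remainder of this section.

\subsection{Reduction of the problem}

Replace $|P|$ by the majorant of Lemma \ref{Ltrig}(c). Split the majorant according to its first frequency $r$ into the part with $r=0$, the parts with $R\le r<2R$ for powers of two $R\le2U$, and the complex conjugates of the latter. There are $O(\log M)$ parts. Each is a convolution of the majorant with a Dirichlet kernel, so its $L^6$ norm is $O(\|P\|_6\log M)$. To the part with $r=0$ we attach the value $R=1$. In every case we put
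\[
T=\min(\Lambda,M/R),
\]
so that $T\ge2V\ge R$. It is thus enough to prove that
\begin{equation}\label{goal1}
\sum_{m\in I}G(x_m,y_m)\ll M^{1+\ep}\|G\|_6
\end{equation}
for every trigonometric polynomial $G$ whose frequencies $(r,t)$ lie in
\begin{equation}\label{spec}
[R,2R)\times[-T,T],\qquad\text{or else, with $R=1$, in}\quad\{0\}\times[-T,T].
\end{equation}

We introduce the parameters
\[
N=\lceil(\lambda R)^{-1/3}\rceil,\qquad K=\frac{RN}T,\qquad\tau=\frac R{T^2}=\frac{K^2}{RN^2}.
\]
They satisfy
\begin{equation}\label{par}
N\le2\Lambda\le M,\qquad T\le\Lambda\le RN,\qquad1\le K\le N,\qquad1\le\lambda RN^3\le8,\qquad\lambda N\le8\tau .
\end{equation}
Let $\bp_m=(x_m,y_m,z_m)$, regarded as a point of $\T^2\times\R$. On this group we define
\begin{equation}\label{defF}
G_n(X,Y,Z)=G(X+2nY+n^2Z,\ Y+nZ),\qquad F=\sum_{n=1}^{N'}G_n\qquad(1\le N'\le N).
\end{equation}

\begin{lemma}\label{Lred}
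To prove Theorem \ref{T3}, it suffices to show that
\begin{equation}\label{goal2}
\sum_{m\in I}|F(\bp_m)|\ll NM^{1+\ep}\|G\|_6
\end{equation}
for all $G$ satisfying \eqref{spec} and all $N'\le N$.
\end{lemma}

\begin{proof}
Shifting the variable gives
\[
\sum_{m\in I}G(x_m,y_m)=\frac1N\sum_{m\in I}\sum_{n=1}^NG(x_{m+n},y_{m+n})+O(N\|G\|_\infty).
\]
By Lemma \ref{Ltrig}(a), the error is $\ll\Lambda M^{1/6}\|G\|_6\le M\|G\|_6$. For $0\le s\le N$ put
\[
u_m(s)=x(m+s)-x_m-2sy_m-s^2z_m,\qquad v_m(s)=y(m+s)-y_m-sz_m .
\]
These functions vanish at $0$, and $v_m'\ll\lambda N$, $u_m'=2v_m\ll\lambda N^2$. By \eqref{par}, the functions $Ru_m$ and $Tv_m$ are therefore $O(1)$, with derivatives $O(1/N)$. The Taylor series of $G$ gives
\[
G(x_{m+n},y_{m+n})=\sum_{i,j\ge0}\frac{(Ru_m(n))^i(Tv_m(n))^j}{i!\,j!}\,G^{i,j}_n(\bp_m),\qquad G^{i,j}=\frac{\partial_X^i\partial_Y^jG}{R^iT^j}.
\]
Each $G^{i,j}$ satisfies \eqref{spec}, and $\|G^{i,j}\|_6\le(4\pi)^{i+j}\|G\|_6$ by Lemma \ref{Ltrig}(b). By partial summation, there is a constant $C=C(A)$ such that
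\[
\Bigl|\sum_{n=1}^NG(x_{m+n},y_{m+n})\Bigr|\le\sum_{i,j\ge0}\frac{C^{i+j}}{i!\,j!}\Bigl(\Bigl|\sum_{n=1}^NG_n^{i,j}(\bp_m)\Bigr|+\frac1N\sum_{N'<N}\Bigl|\sum_{n=1}^{N'}G_n^{i,j}(\bp_m)\Bigr|\Bigr).
\]
Summing over $m$ and applying \eqref{goal2} to each $G^{i,j}$, we obtain \eqref{goal1}.
\end{proof}

\subsection{A sixth power large sieve inequality}

Two quantities describe the spacing of the points $\bp_m$. For $m\in I$, let $w_m$ be the number of integers $m'\in I$ such that
\begin{equation}\label{defw}
\|x_m-x_{m'}\|\le\frac1R,\qquad\|y_m-y_{m'}\|\le\frac1{RN},\qquad|z_m-z_{m'}|\le\frac1{RN^2}.
\end{equation}
Next, given $b\in\R$ and an integer $1\le n\le N$, form the union of the intervals $[z_m-2\tau,z_m+2\tau]$ over those $m\in I$ for which
\begin{equation}\label{defsigma}
\|y_m+nz_m-b\|\le4N\tau .
\end{equation}
Let $\sigma$ be the supremum, over $b$ and $n$, of the measure of this union.

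\begin{lemma}\label{Lsieve}
If $G$ satisfies \eqref{spec} and $F$ is given by \eqref{defF}, then
\[
\sum_{m\in I}\frac{|F(\bp_m)|^6}{w_m}\ll M^\ep N^6T^3\sigma\,\|G\|_6^6 .
\]
\end{lemma}

\begin{proof}
a) \emph{Decoupling on a box.} Fix a Schwartz function $\psi$ with $|\psi|\ge1$ on $[-1,1]^3$ and with Fourier transform supported in $[-\frac12,\frac12]^3$. Put
\[
Q=[-N^2\tau,N^2\tau]\times[-N\tau,N\tau]\times[-\tau,\tau],\qquad\Psi(X,Y,Z)=\psi\Bigl(\frac X{N^2\tau},\frac Y{N\tau},\frac Z\tau\Bigr).
\]
We claim that, for every point $\bc$,
\begin{equation}\label{local}
\int_Q|F(\bc+\bu)|^6d\bu\ll K^{\ep-3}N^5\sum_{n=1}^N\int_{\R^3}|G_n(\bc+\bu)\Psi(\bu)|^6d\bu .
\end{equation}
In the second case of \eqref{spec} we have $T=\Lambda$ and $K\le2$, so this is H\"older's inequality.

In the first case, the frequencies of $G_n$ are the points $(r,\ t+2rn,\ rn^2+tn)$. We change variables so that the three frequency coordinates are divided by $R$, $2RN$ and $RN^2$ respectively. The resulting points $\xi$ satisfy
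\[
1\le\xi_1<2,\qquad\Bigl|\frac{\xi_2}{\xi_1}-\frac nN\Bigr|=\frac{|t|}{2rN}\le\frac1{2K},\qquad\Bigl|\xi_3-\frac{\xi_2^2}{\xi_1}\Bigr|=\frac{t^2}{4rRN^2}\le\frac1{4K^2}.
\]
Multiplication by $\Psi$ moves each new coordinate by at most $1/(2K^2)$. Hence the rescaled spectrum of $G_n(\bc+\cdot)\Psi$ lies in $\Gamma_j$ with $j=\lfloor nK/N\rfloor$, for an absolute constant $C$. We group the terms according to $j$ and apply Lemma \ref{Ldec}. Each group has at most $2N/K$ terms, so H\"older's inequality within the groups gives the factor $K^{2+\ep}(N/K)^5$. This proves \eqref{local}.

\smallskip
b) \emph{From points to an integral.} Let $B$ be the box centred at the origin with sides $1/R$, $1/(RN)$ and $1/(RN^2)$. The three frequency coordinates of $F$ are bounded by $2R$, $5RN$ and $3RN^2$. Hence $F=F*\phi$, where $\phi(X,Y,Z)=(RN)^3\phi_0(RX,RNY,RN^2Z)$ and $\phi_0$ is a fixed Schwartz function whose Fourier transform is $1$ on $[-5,5]^3$. Tile $\R^3$ by the translates $B+\bv_{\mathbf j}$, indexed in the natural way by $\mathbf j\in\Z^3$. By H\"older's inequality,
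\[
|F(\bp_m)|^6\ll(RN)^3\sum_{\mathbf j\in\Z^3}(1+|\mathbf j|)^{-4}\int_{\bp_m+B}|F(\bc+\bv_{\mathbf j})|^6d\bc .
\]
If a point of $\T^2\times\R$ lies in exactly $l$ of the boxes $\bp_m+B$, then $w_m\ge l$ for each of them. Writing $E$ for the union of these boxes, we deduce that
\begin{equation}\label{sample}
\sum_{m\in I}\frac{|F(\bp_m)|^6}{w_m}\ll(RN)^3\sup_{\bv}\int_E|F(\bc+\bv)|^6d\bc .
\end{equation}

\smallskip
c) \emph{Summation over the boxes.} Let $E^*$ be the set of $(X,Y,Z)\in\T^2\times\R$ such that $\|Y-y_m\|\le2N\tau$ and $|Z-z_m|\le2\tau$ for some $m\in I$. Since $B\subset Q$, we have $E-\bu\subset E^*$ for every $\bu\in Q$. Using \eqref{local} and $\int|\Psi|^6\ll\operatorname{vol}Q$, we find that
\begin{align*}
\int_E|F(\bc+\bv)|^6d\bc&\le\frac1{\operatorname{vol}Q}\int_{E^*}\int_Q|F(\bc+\bv+\bu)|^6d\bu\,d\bc\\
&\ll K^{\ep-3}N^5\sum_{n=1}^N\sup_{\bv'}\int_{E^*}|G_n(\bc+\bv')|^6d\bc .
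\end{align*}
In the last integral, write $\bc=(X,Y,Z)$ and integrate first over $X\in\T$. The result is a function of $b=Y+nZ$ alone, whose integral over $b\in\T$ is $\|G\|_6^6$. For fixed $b$, a point $(X,b-nZ,Z)$ can lie in $E^*$ only if $|Z-z_m|\le2\tau$ for some $m$ satisfying \eqref{defsigma}. Such $Z$ form a set of measure at most $\sigma$. So the last integral is at most $\sigma\|G\|_6^6$. Since $(RN)^3K^{-3}=T^3$, the lemma follows from \eqref{sample}.
\end{proof}

\subsection{The spacing problem}

\begin{lemma}\label{Lspace}
Put $W=\sum_{m\in I}w_m$. We always have $\sigma\ll\tau+\lambda M$. If $I$ has no exceptional pair, then $W\ll M\log M$. If it has one, then, with $\Delta$ as in \eqref{reg},
\[
\sigma\ll\tau\Delta M\qquad\text{and}\qquad W\ll M\log M+\frac M{\Delta R^2N}.
\]
\end{lemma}

\begin{proof}
a) The first bound for $\sigma$ holds because $z(I)$ has length $O(\lambda M)$. Suppose that $(q,a)$ is exceptional. If $\tau\ge\lambda M$, then $\sigma\ll\tau\le\tau\Delta M$. Otherwise $q\tau\le4\Delta$ by \eqref{Delta}. We multiply \eqref{defsigma} by $q$ and use $\|nqz_m\|\le N\Delta$. This gives $\|g(m)\|\le17N\Delta$, where $g(s)=qy(s)-as-qb$.

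By \eqref{reg}, we have $|g'|\asymp\Delta$ on $I$. So Lemma \ref{Lclass}(d) confines $m$ to $O(\Delta M)$ intervals of length $O(N)$. On each of these $z$ varies by $O(\lambda N)=O(\tau)$. Hence $\sigma\ll\tau\Delta M$.

\smallskip
b) The pairs $m=m'$ contribute $O(M)$ to $W$. By symmetry, it remains to count the pairs with $m'=m+k$ and $k\ge1$. The third condition in \eqref{defw} gives $k\le2/(\lambda RN^2)\le2N$. We treat separately the $O(\log M)$ ranges $\kappa/2<k\le\kappa$, where $\kappa\le4N$ is a power of two. With $\eta=1/(RN)$, the second condition gives an integer $\nu$ such that
\begin{equation}\label{ycond}
|y(m+k)-y(m)-\nu|\le\eta .
\end{equation}
Since $y(m+k)-y(m)$ is a value of $kz$ on $I$, the pair $(k,\nu)$ belongs to the set $\mathcal L$ of Lemma \ref{Llat} with $\delta=\eta+A\kappa\lambda M$.

The derivative of $y(s+k)-y(s)$ is at least $\kappa\lambda/4$, and $\eta/(\kappa\lambda)\gg1$ by \eqref{par}. For given $(k,\nu)$, the number of $m\in I$ satisfying \eqref{ycond} is therefore
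\begin{equation}\label{perpair}
\ll\min\Bigl(M,\frac\eta{\kappa\lambda}\Bigr)\ll\frac{M\eta}\delta .
\end{equation}
We distinguish three cases.

First, if $\#\mathcal L\ll\kappa\delta$, the range contributes $O(M\kappa\eta)=O(M)$.

Secondly, suppose that $\mathcal L$ consists of multiples of a coprime pair which is not exceptional. By Lemma \ref{Llat}, either $\#\mathcal L\le2\kappa/\Lambda\ll1$ or $\#\mathcal L\le\delta\Lambda$. By \eqref{perpair}, the range contributes $O(M+M\eta\Lambda)=O(M)$.

Thirdly, there remain the pairs $(k,\nu)=(lq,la)$ with $(q,a)$ exceptional. We count these for all ranges together, and now use the first condition in \eqref{defw}. It says that $\|g(m)\|\le1/R$, where $g(s)=x(s+k)-x(s)-2\nu s$. For $s,s+k\in I$ we have
\[
\tfrac12g'(s)=y(s+k)-y(s)-\nu=\int_s^{s+k}\Bigl(z(u)-\frac aq\Bigr)du ,
\]
and by \eqref{reg} the modulus of this lies between $l\Delta/2$ and $l\Delta$. Thus \eqref{ycond} forces $l\le2\eta/\Delta$, and in particular $Rl\Delta\le2$. Also $Ml\Delta\ge1$. By Lemma \ref{Lclass}(d), the number of $m$ for each $l$ is
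\[
\ll(1+Ml\Delta)\Bigl(1+\frac1{Rl\Delta}\Bigr)\ll\frac MR .
\]
The total is $O(M\eta/(R\Delta))=O(M/(\Delta R^2N))$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

We have $T^3\tau=RT\le M$ and $\lambda T^3\le1$. Lemma \ref{Lspace} and \eqref{par} therefore give, in all cases,
\[
WT^3\sigma\ll M\log M\,(RT+\lambda T^3M)+\frac{M^2T}{RN}\ll M^2\log M .
\]
By H\"older's inequality and Lemma \ref{Lsieve},
\[
\Bigl(\sum_{m\in I}|F(\bp_m)|\Bigr)^6\le(M+1)^4\,W\sum_{m\in I}\frac{|F(\bp_m)|^6}{w_m}\ll N^6M^{6+\ep}\|G\|_6^6 .
\]
This is \eqref{goal2}, and Lemma \ref{Lred} completes the proof.\qed

\section{Proof of Theorem \ref{T2}}

We prove the bound for $S(I)$, where $I$ is any interval of length at most $M$. In this section we put
\[
\gamma=\tfrac1{100},\qquad\delta=\lambda^{3/7+\gamma},\qquad L=\lambda^{-9/28}.
\]

\paragraph{Step 0: removal of the major arcs.}
Since $\Lambda\lambda^{1/14}=\lambda^{-11/42}$ and $11/42>1/4$, the case $M>\Lambda$ follows from the case $M=\Lambda$ by subdivision. So let $M\le\Lambda$.

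For coprime $q,a$ with $1\le q\le\Lambda$, consider the arc of real numbers $\alpha$ with $|q\alpha-a|<\delta$. Two distinct arcs are at distance at least $(1-2\Lambda\delta)\Lambda^{-2}\ge\frac12\lambda^{2/3}$. As $z(I)$ has length $O(\lambda^{2/3})$, it meets $O(1)$ arcs. By Lemma \ref{Lmaj}, the corresponding parts of $I$ contribute
\[
\ll\lambda^{-\ep}\bigl(M\lambda^{1/14+\gamma/6}+M\lambda^{1/12}+\lambda^{-1/4}\bigr),
\]
which is acceptable for small $\ep$. The rest of $I$ splits into $O(1+M/L)$ intervals $J$ such that
\begin{equation}\label{minor}
|J|\le L,\qquad\|qz(s)\|\ge\delta\quad(s\in J,\ 1\le q\le\Lambda).
\end{equation}
Since $\lambda^{-1/4}/L=\lambda^{1/14}$, it suffices to prove that $S(J)\ll\lambda^{-1/4}$.

\paragraph{Step 1: two A-processes.}
Let $H=\lfloor\lambda^{-1/7}\rfloor$, so that $H^2\le L$. Applying Lemma \ref{Lclass}(a) with the parameters $H$ and $H^2$, we get
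\[
|S(J)|^4\ll\frac{L^4}{H^2}+\frac{L^3}{H^3}\,\Sigma,\qquad\text{where }\Sigma=\sum_{h\le H}\sum_{l\le H^2}|S_{h,l}|.
\]
Here $S_{h,l}$ has the phase $g(s)=f(s+h+l)-f(s+h)-f(s+l)+f(s)$, and is taken over the $m$ with $m,m+h+l\in J$. Put $k=2hl$. Then $g'$ takes its values in $kz(J)$, and $g''\asymp k\lambda$. As $L^4H^{-2}\asymp\lambda^{-1}$, we have to show that
\begin{equation}\label{Sigma}
\Sigma\ll LH\asymp\lambda^{-13/28}.
\end{equation}

Let $\mathcal Z$ be the interval of points within $\lambda^{1+2\gamma}L$ of $z(J)$. Its length is $O(\lambda^{19/28})$. By \eqref{minor}, every fraction in $\mathcal Z$ has denominator at least
\begin{equation}\label{den}
\min\bigl(\Lambda,\ \delta\lambda^{-1-2\gamma}L^{-1}\bigr)=\lambda^{-1/4-\gamma}.
\end{equation}
We write $\Sigma=\Sigma_1+\Sigma_2$, where $\Sigma_2$ consists of the terms for which $k\mathcal Z$ contains an integer.

\paragraph{Step 2: a bound for $\Sigma_1$.}
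Fix $\alpha\in z(J)$. For a term of $\Sigma_1$, the distance $\rho$ from $kz(J)$ to $\Z$ is at least $k\lambda^{1+2\gamma}L$. Hence $\|k\alpha\|\le\rho+Ak\lambda L\ll\lambda^{-2\gamma}\rho$, and Lemma \ref{Lclass}(b) gives
\[
S_{h,l}\ll\lambda^{-2\gamma}\min\bigl(L,\|k\alpha\|^{-1}\bigr).
\]
By Dirichlet's theorem, there are coprime $q,a$ with $1\le q\le1/\delta$ and $|q\alpha-a|<\delta$. By \eqref{minor}, we have $q>\Lambda$. In a block of at most $q/2$ consecutive values of $k$, the points $k\alpha$ are $1/(2q)$-spaced modulo $1$. Thus
\[
\sum_{k\le2H^3}\min\bigl(L,\|k\alpha\|^{-1}\bigr)\ll\Bigl(\frac{H^3}q+1\Bigr)(L+q\log q)\ll\delta^{-1}\log\frac1\lambda,
\]
where we used $H^3L/\Lambda\le\lambda^{-5/12}$. The divisor bound now gives $\Sigma_1\ll\lambda^{-3/7-3\gamma-\ep}$. This is enough for \eqref{Sigma}, because $3\gamma<1/28$.

\paragraph{Step 3: a bound for $\Sigma_2$.}
An interval $\mathcal Y$ contains at most $1+D^2|\mathcal Y|$ reduced fractions with denominator at most $D$. By dyadic summation, for $1\le D_1\le D_2$,
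\begin{equation}\label{farey}
\sum_{\substack{b/c\in\mathcal Y,\ (b,c)=1\\ D_1\le c\le D_2}}\frac1c\ll\frac1{D_1}+D_2|\mathcal Y| .
\end{equation}
Since $k\lambda L\ll\lambda^{1/4}$, Lemma \ref{Lclass}(c) gives $S_{h,l}\ll(hl\lambda)^{-1/2}$. For each term of $\Sigma_2$, the interval $2h\mathcal Z$ contains a reduced fraction $b/c$ with $c\mid l$. Summing first over the multiples $l\le H^2$ of $c$, we obtain
\[
\Sigma_2\ll\sum_{h\le H}\ \sum_{\substack{b/c\in2h\mathcal Z,\ (b,c)=1\\ c\le H^2}}\frac H{c\,(h\lambda)^{1/2}} .
\]
By \eqref{farey}, the terms with $c\ge\lambda^{-1/4}$ contribute
\[
\ll H^{3/2}\lambda^{-1/2}\bigl(\lambda^{1/4}+H^3\lambda^{19/28}\bigr)\ll\lambda^{-13/28}.
\]
For the other terms put $k'=2hc$, so that $k'\le2\lambda^{-11/28}$. Each such term is $O(\lambda^{-5/7}/k')$. The fraction $b/k'$ lies in $\mathcal Z$; let $a/q$ be its reduced form. Then $q\mid k'$, and for given $a/q$ and $k'$ there are $O(\lambda^{-\ep})$ triples $(h,b,c)$. We sum over $k'$, and then over $a/q$ by \eqref{den} and \eqref{farey}. These terms contribute
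\[
\ll\lambda^{-5/7-2\ep}\bigl(\lambda^{1/4+\gamma}+\lambda^{-11/28}\lambda^{19/28}\bigr)\ll\lambda^{-13/28}
\]
when $\ep\le\gamma/2$. This proves \eqref{Sigma}, and Theorem \ref{T2} follows.\qed

\section{Proof of Theorem \ref{T1}}

\paragraph{Step 0: the size of $M$.}
The bound \eqref{main} is trivial for $M\le\lambda^{-1/4}$. For $\lambda^{-1/4}\le M\le\lambda^{-3/7}$ it follows from Theorem \ref{T2}, since then $M\lambda^{1/14}\le M^{5/6}$. It therefore suffices to prove that
\begin{equation}\label{final}
S(I)\ll M^{5/6+\ep}\qquad\text{whenever }|I|\le M\text{ and }\lambda^{-3/7}\le M\le\lambda^{-1/2}.
\end{equation}
Indeed, a sum of length $M>\lambda^{-1/2}$ splits into $O(M\lambda^{1/2})$ sums of length at most $\lambda^{-1/2}$, each of which is $O(\lambda^{-5/12-\ep})$ by \eqref{final}.

\paragraph{Step 1: passage to regular intervals.}
In the range of \eqref{final} we have $M\lambda^{1/12}+\lambda^{-1/4}\ll M^{5/6}$. So a subinterval $J$ of $I$ satisfies $S(J)\ll M^{5/6+\ep}$ in each of the following cases:
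\begin{enumerate}
\item[(i)] $|J|\le\lambda^{-3/7}$, by Theorem \ref{T2};
\item[(ii)] $J$ has an exceptional pair with $\Delta_J(q,a)|J|\le1$, by Lemma \ref{Lmaj}.
\end{enumerate}
Suppose that $I$ has an exceptional pair $(q,a)$. The part of $I$ where $|qz-a|\le1/M$ falls under (ii). We cut the rest into $O(\log M)$ intervals, on each of which $|qz-a|$ varies by a factor at most $2$. Each of these is regular or falls under (ii).

Thus, whether or not $I$ has an exceptional pair, we need only treat regular intervals not covered by (i). Changing notation, we assume that $I$ is regular and that $M=|I|$ lies between $\lambda^{-3/7}$ and $\lambda^{-1/2}$.

\paragraph{Step 2: shift and Taylor's formula.}
Let $H=\lfloor M^{1/3}/2\rfloor$. Then
\[
S(I)=\frac1H\sum_{m\in I}\sum_{h=1}^He(f(m+h))+O(H).
\]
Fix $\alpha\in z(I)$. For $m\in I$ and real $0\le h\le H$, write
\[
f(m+h)=f(m)+hx_m+h^2y_m+\tfrac13\alpha h^3+\rho_m(h).
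\]
We have $\rho_m'(0)=\rho_m''(0)=0$ and $\rho_m'''(h)=2(z(m+h)-\alpha)\ll\lambda M$. Hence $\rho_m'(h)\ll\lambda MH^2\le1/H$, because $H^3\le M$ and $\lambda M^2\le1$. We remove $\rho_m$ by partial summation and then sum over $m$. For some integer $1\le H'\le H$, this gives
\begin{equation}\label{shift}
S(I)\ll H+\frac1H\sum_{m\in I}|P(x_m,y_m)|,\qquad P(X,Y)=\sum_{h=1}^{H'}e\bigl(\tfrac13\alpha h^3\bigr)e(hX+h^2Y).
\end{equation}

\paragraph{Step 3: the sixth moment of $P$.}
By orthogonality, $\|P\|_6^6$ is at most the number of solutions of
\[
h_1^j+h_2^j+h_3^j=h_4^j+h_5^j+h_6^j\quad(j=1,2),\qquad1\le h_i\le H .
\]
We recall the classical count. The equations imply that $(h_1-h_4)(h_2-h_4)=(h_5-h_3)(h_6-h_3)$. There are $O(H^3)$ solutions for which both sides vanish. Otherwise, once $h_1,h_2,h_4$ are chosen, there are $O(H^\ep)$ choices for the two factors on the right, and the linear equation then determines $h_3$. Thus $\|P\|_6\ll H^{1/2+\ep}$.

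\paragraph{Step 4: the mean value theorem.}
We apply Theorem \ref{T3} with $U=H$ and $V=H^2$. This is allowed, since $I$ is regular, $M\ge\lambda^{-2/5}$, $H^2\le M^{2/3}/4\le\Lambda/2$ and $4H^3\le M$. From \eqref{shift} we obtain
\[
S(I)\ll H+M^{1+\ep}H^{-1/2}\ll M^{5/6+\ep}.
\]
This proves \eqref{final}, and hence Theorem \ref{T1}.\qed

\end{document}
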